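\documentclass[a4paper,11pt]{article}
\usepackage[margin=1.3in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmq}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\HS}{\mathrm{HS}}

\begin{document}

\title{A sharp generating function bound for harmonic functions of polynomial growth under nonnegative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $h_d(M)$ be the dimension of the space of harmonic functions of growth at most $d$ on a complete $n$-manifold with nonnegative Ricci curvature. Yau's conjectured inequality $h_d(M)\leq h_d(\R^n)$ is now known to be false. We prove that it is true at the level of generating functions: $\sum_d h_d(M)q^d\leq\sum_d h_d(\R^n)q^d$ for all $q\in(0,1)$, with no assumption on volume growth. It follows that Yau's inequality holds in infinitely many integer degrees on each manifold, and in every positive integer degree up to a factor $\sqrt{8\min(d,n)}$. We obtain the analogous bound for holomorphic functions on K\"ahler manifolds, and a quantitative form of the Li--Tam theorem on linear growth.
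\end{abstract}

\section{Introduction}

A recurring theme in comparison geometry is that a lower bound on the Ricci curvature prevents a space from carrying more of some structure than the model space does. The Bishop--Gromov inequality says this about volume. We are interested in the corresponding statement for harmonic functions.

Throughout, $M$ is a complete connected Riemannian manifold of dimension $n\geq2$ with $\Ric\geq0$, and $o\in M$ is a fixed point. For $d\geq0$, let $\mathcal H_d(M)$ be the space of harmonic functions such that $|u|\leq C(1+d(o,\cdot))^d$ for some $C$, and let $h_d(M)$ be its dimension. For integer $d$,
\begin{equation}\label{euclid}
h_d(\R^n)=\binom{d+n-1}{n-1}+\binom{d+n-2}{n-1},\qquad \sum_{d\geq0}h_d(\R^n)q^d=\frac{1+q}{(1-q)^n}.
\end{equation}
Yau \cite{Yau} asked whether $h_d(M)$ is finite, and whether it is at most $h_d(\R^n)$.

Li and Tam \cite{LT} proved the sharp bound $h_1(M)\leq n+1$, in which equality characterizes $\R^n$ \cite{CCM}. Finiteness in every degree is due to Colding and Minicozzi \cite{CM97}, and the bound $h_d(M)\leq C(n)d^{n-1}$ was obtained in \cite{CM98,Li}. These proofs rest on doubling, Poincar\'e and mean value inequalities, whose constants are exponential in $n$. Estimates with the Euclidean constant, asymptotically as $d\to\infty$, were found by Li and Wang \cite{LW} for nonnegative sectional curvature. Huang \cite{Hua} found such estimates for manifolds with maximal volume growth and a unique tangent cone at infinity.

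The sharp inequality itself is false. Donnelly \cite{Don} disproved it for non-integer degrees, and counterexamples in integer degrees appeared in 2026 \cite{OA1,OA2}. For instance, given $c<9/4$ and a large integer $d$, there is a metric on $\R^3$, which may depend on $d$, with $h_d\geq c\,h_d(\R^3)$. To our knowledge, it has remained open whether some sharp comparison with $\R^n$ holds for all manifolds with $\Ric\geq 0$, and even whether a single manifold can violate Yau's inequality in all large degrees.

We answer both questions. Define the \emph{growth orders} of $M$ by
$$d_i:=\inf\{d\geq0;\ h_d(M)\geq i\},\qquad i\geq1,$$
with the conventions $\inf\emptyset=\infty$ and $q^\infty=0$.

\begin{thm}\label{thm_main}
For every $q\in(0,1)$,
$$\sum_{i\geq1}q^{d_i}\leq\frac{1+q}{(1-q)^{n-1}}.$$
In particular,
\begin{equation}\label{series}
\sum_{d=0}^\infty h_d(M)\,q^d\leq\sum_{d=0}^\infty h_d(\R^n)\,q^d .
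\end{equation}
\end{thm}

Both inequalities are equalities on $\R^n$. For the cone over a closed manifold, the first one can be deduced by subordination from the heat trace comparison of B\'erard and Gallot \cite{BG}. That argument is not available in general, since the asymptotic cones of $M$ need not be metric cones when the volume growth is not maximal. Our proof does not use asymptotic cones.

\begin{cor}\label{cor_main}
\begin{enumerate}
\item There are infinitely many integers $d$ with $h_d(M)\leq h_d(\R^n)$.
\item For every integer $d\geq1$,
$$h_d(M)\leq\sqrt{\frac{8d(n-1)}{d+n-1}}\;h_d(\R^n).$$
\end{enumerate}
\end{cor}

For a fixed degree, the excess over the Euclidean count is thus bounded independently of the dimension. For $n=3$ it is less than $4$, to be compared with the value $9/4$ approached in \cite{OA2}. We do not know whether the square root can be replaced by a universal constant.

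There is a parallel problem on a K\"ahler manifold of complex dimension $m$, for the space $\mathcal O_d(M)$ of holomorphic functions of growth at most $d$. The bound $\dim\mathcal O_d(M)\leq\dim\mathcal O_d(\C^m)$ is known for nonnegative bisectional curvature \cite{Ni,CFYZ}, and for nonnegative holomorphic sectional curvature \cite{Liu}. The next result only assumes a bound on the Ricci curvature.

\begin{thm}\label{thm_kahler}
Suppose that $M$ is K\"ahler of complex dimension $m$, and let $d_i^{\C}:=\inf\{d\geq0;\ \dim_\C\mathcal O_d(M)\geq i\}$. Then for every $q\in(0,1)$,
$$\sum_{i\geq1}q^{d_i^{\C}}\leq(1-q)^{-m}.$$
Consequently $\dim\mathcal O_d(M)\leq\dim\mathcal O_d(\C^m)$ for infinitely many integers $d$, and $\dim\mathcal O_d(M)\leq\sqrt{8dm/(d+m)}\,\dim\mathcal O_d(\C^m)$ for all integers $d\geq1$.
\end{thm}

Close to linear growth, we can do better than what Theorem \ref{thm_main} gives.

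\begin{thm}\label{thm_linear}
For $0\leq\epsilon<1/2$,
$$h_{1+\epsilon}(M)\leq1+\frac{n}{(1-2\epsilon)^2}.$$
In particular, $h_d(M)\leq n+1$ for all $d<1+1/(4n+4)$.
\end{thm}

The case $\epsilon=0$ is the theorem of Li and Tam. Other gap statements for almost linear growth, connected with transformation theorems, appear in \cite{HH,Che}.

For Theorem \ref{thm_linear} we draw on the work of Bertrand and Fathi \cite{BF} on RCD$(1,\infty)$ spaces. Their idea is to keep the Hessian term in Bochner's formula, and to read it as a measure of how far a gradient is from being constant. For an almost extremal eigenfunction this term is small, and they deduce that the spectrum almost contains that of the Ornstein--Uhlenbeck operator, by way of Hermite polynomials. We apply this idea to the heat kernel measures of $M$, which satisfy the same Poincar\'e inequality as a Gaussian measure. Theorem \ref{thm_linear} comes from a matrix version of their key lemma. For Theorem \ref{thm_main} the Hessian term plays the opposite role: it \emph{forces} gradients to oscillate. This leads to a Harnack inequality that is exact on $\R^n$, and to an upper bound for the whole spectrum in terms of the Hermite spectrum. Counting functions through the trace of a reproducing kernel goes back to \cite{CM98,Li}.

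Section 2 gathers the facts we need on heat kernels and singular values. Theorem \ref{thm_main}, Corollary \ref{cor_main} and Theorem \ref{thm_kahler} are proved in Section 3, and Theorem \ref{thm_linear} in Section 4.

\section{Preliminaries}

\subsection{Heat kernel measures}

Let $P_t=e^{t\Delta}$ be the heat semigroup, $H_t$ its kernel, and $(X_t)$ the diffusion with generator $\Delta$. We write $\nu_{x,t}:=H_t(x,\cdot)\vol$ for the law of $X_t$ started at $x$, and $\nu_t:=\nu_{o,t}$.

Since $\Ric\geq0$, the process $d(x,X_t)$ is dominated by the distance to the origin of the corresponding diffusion in $\R^n$ \cite[Section 3.5]{Hsu}. Hence
\begin{equation}\label{moment}
\int e^{c\,d(x,\cdot)^2}d\nu_{x,t}\leq(1-4ct)^{-n/2},\qquad 0\leq c<\frac1{4t},
\end{equation}
and, by Doob's inequality in $\R^n$,
\begin{equation}\label{exit}
\mathbb P_x\Big(\sup_{s\leq t}d(x,X_s)\geq r\Big)\leq2^{n/2}e^{-r^2/(8t)}.
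\end{equation}
This justifies the use of It\^o's formula for functions of polynomial growth. Namely, if $W$ is smooth on $M\times[0,a]$, has polynomial growth, and satisfies $(\partial_\sigma+\Delta)W\geq F\geq0$, then
\begin{equation}\label{maxp}
P_aW(\cdot,a)-W(\cdot,0)\geq\int_0^aP_\sigma F(\cdot,\sigma)\,d\sigma .
\end{equation}
Likewise, if $g$ is smooth and $g$, $\Delta g$ have polynomial growth, then $\partial_tP_tg=\Delta P_tg=P_t\Delta g$.

We shall also use the gradient bound and the local Poincar\'e inequality \cite[Sections 3.2 and 4.7]{BGL}: for locally Lipschitz $f$ of polynomial growth,
\begin{equation}\label{local}
|\nabla P_tf|\leq P_t|\nabla f|,\qquad\Var_{\nu_{x,t}}(f)\leq2t\int|\nabla f|^2d\nu_{x,t}.
\end{equation}
Finally, by the Cheng--Yau estimate \cite{CY}, the gradient of a function in $\mathcal H_d(M)$, $d\geq1$, has growth at most $d-1$.

\subsection{Singular values}

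For a compact operator $A$ between Hilbert spaces, $\sigma_1(A)\geq\sigma_2(A)\geq\dots$ are its singular values, and $\|A\|_\HS^2=\sum_k\sigma_k(A)^2$. The norm of $\wedge^NA$ is $\sigma_1(A)\cdots\sigma_N(A)$. Therefore, for vectors $\varphi_1,\dots,\varphi_N$ and bounded linear forms $\ell_1,\dots,\ell_N$,
\begin{equation}\label{det}
\big|\det\big(\ell_k(A\varphi_{k'})\big)_{k,k'\leq N}\big|\leq\prod_{k=1}^N\|\ell_k\|\,\sigma_k(A)\,\|\varphi_k\|.
\end{equation}
The following lemma turns a bound at each scale into a bound on growth rates.

\begin{lem}\label{lem_count}
Let $E_0,E_1,\dots$ be Hilbert spaces, and let $A_l:E_l\to E_{l-1}$ be operators with $\|A_l\|_\HS^2\leq Z$ for all $l\geq1$. Let $q\in(0,1)$ and $e_1\leq\dots\leq e_{N_0}$. Assume there is $c\in(0,1]$ such that, for all $N\leq N_0$ and all large $L$,
$$\prod_{k=1}^N\sigma_k(A_1\cdots A_L)^2\geq c\,q^{L(e_1+\dots+e_N)}.$$
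Then $\sum_{k\leq N_0}q^{e_k}\leq Z$.
\end{lem}

\begin{proof}
Set $b_k:=\prod_{l\leq L}\sigma_k(A_l)^{2/L}$. By the arithmetic-geometric mean inequality, $\sum_kb_k\leq Z$. Since the norm of $\wedge^N$ is submultiplicative, the assumption gives
$$\prod_{k\leq N}\big(c^{1/L}q^{e_k}\big)\leq\prod_{k\leq N}b_k\qquad\text{for all }N\leq N_0.$$
Both sequences are nonincreasing, and weak logarithmic majorization implies weak majorization \cite[Chapter 1]{Sim}. Hence $c^{1/L}\sum_{k\leq N_0}q^{e_k}\leq Z$, and we let $L\to\infty$.
\end{proof}

\section{Comparison with the Hermite spectrum}

For $0<s<t$, we view $P_{t-s}$ as an operator from $L^2(\nu_t)$ to $L^2(\nu_s)$. On $\R^n$ its singular vectors are the Hermite polynomials, and those of degree $k$ have singular value $(s/t)^{k/2}$. Its squared Hilbert--Schmidt norm is then $(1-s/t)^{-n}$. We first show that this value cannot be exceeded on $M$.

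\subsection{Main lemma}

The difference $P_a(|\nabla g|^2/g)-|\nabla P_ag|^2/P_ag$ measures the oscillation of $\nabla\log g$. The next lemma bounds it from below, using the Hessian term in Bochner's formula. It is a linearized form of an inequality of Bakry and Ledoux \cite{BL}, and we include the short proof.

\begin{lem}\label{lem_main}
Let $g$ be smooth, with $\inf g>0$ and with $g$, $|\nabla g|$, $\Delta g$ bounded. Then for all $a>0$ and $\beta\in\R$,
$$\frac{|\nabla P_ag|^2}{P_ag}\leq P_a\Big(\beta^2\frac{|\nabla g|^2}{g}+(1-\beta^2)\Delta g\Big)+\frac{n(1-\beta)^2}{2a}P_ag .$$
\end{lem}

\begin{proof}
For $\sigma\in[0,a]$, set $g_\sigma:=P_{a-\sigma}g$ and
$$J:=\frac{|\nabla g_\sigma|^2}{g_\sigma}-\Delta g_\sigma=-g_\sigma\Delta\log g_\sigma .$$
The function $J$ is bounded. By Bochner's formula,
$$(\partial_\sigma+\Delta)J=2g_\sigma\Big(|\Hess\log g_\sigma|^2+\Ric(\nabla\log g_\sigma,\nabla\log g_\sigma)\Big)\geq\frac{2J^2}{ng_\sigma}.$$
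Let $p(\sigma):=1+(\beta-1)\sigma/a$ and $W:=p^2J+\frac n2(p')^2\sigma g_\sigma$. Then
$$(\partial_\sigma+\Delta)W\geq\frac{2}{ng_\sigma}\Big(pJ+\frac n2p'g_\sigma\Big)^2\geq0.$$
By \eqref{maxp} we have $W(\cdot,0)\leq P_aW(\cdot,a)$, that is
$$\frac{|\nabla P_ag|^2}{P_ag}-P_a\Delta g\leq\beta^2P_a\Big(\frac{|\nabla g|^2}{g}-\Delta g\Big)+\frac{n(1-\beta)^2}{2a}P_ag.\qedhere$$
\end{proof}

\subsection{Spectral properties}

We now integrate Lemma \ref{lem_main} along a path in space and time. For $s=0$, the following estimate is Wang's Harnack inequality with exponent two \cite{Wan97}. Interpolations of a similar kind, with two different times, are used in \cite{Wan11,BBG}. What matters here is that both the prefactor and the exponent take their Euclidean values.

\begin{prop}\label{prop_harnack}
For all $x,y\in M$ and $0\leq s<t$,
$$\int\frac{H_{t-s}(y,z)^2}{H_t(x,z)}\,d\vol(z)\leq\Big(\frac{t^2}{t^2-s^2}\Big)^{n/2}\exp\Big(\frac{d(x,y)^2}{2(t+s)}\Big).$$
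\end{prop}

\begin{proof}
Call $K$ the right-hand side. By duality in $L^2(\nu_{x,t})$, it is enough to prove that
\begin{equation}\label{harnack}
\big(P_{t-s}\varphi(y)\big)^2\leq K\,P_t(\varphi^2)(x)
\end{equation}
for nonnegative $\varphi\in C_c^\infty(M)$. We may add to $\varphi$ a positive constant, which is sent to zero at the end.

Set $\kappa:=2s/(t^2-s^2)$ and, for $a\in[0,t]$,
$$\theta(a):=\frac{\kappa a}{\sqrt{1+\kappa^2a^2}}\in[0,1),\qquad b(a):=\int_a^t(1-\theta).$$
Since $\sqrt{1+\kappa^2t^2}=(t^2+s^2)/(t^2-s^2)$, we have
\begin{equation}\label{integrals}
\int_0^t\theta\,da=s,\qquad\int_0^t\frac{1-\sqrt{1-\theta^2}}{a}\,da=\log\frac{1+\sqrt{1+\kappa^2t^2}}2=\log\frac{t^2}{t^2-s^2}.
\end{equation}
In particular $b(0)=t-s$ and $b(t)=0$. Define
$$u_a:=P_{b(a)}\varphi,\qquad\Psi(a,\cdot):=P_a(u_a^2).$$
The function $g=u_a^2$ satisfies the assumptions of Lemma \ref{lem_main}. As $b'=\theta-1$,
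$$\partial_a\Psi=P_a\big(2|\nabla u_a|^2+2\theta\,u_a\Delta u_a\big).$$
We choose $\beta:=\sqrt{(1-\theta)/(1+\theta)}$, so that
$$\frac{1-\beta^2}{1+\beta^2}=\theta,\qquad\frac1{1+\beta^2}=\frac{1+\theta}2,\qquad\frac{(1-\beta)^2}{1+\beta^2}=1-\sqrt{1-\theta^2}.$$
With this choice,
$$\beta^2\frac{|\nabla g|^2}{g}+(1-\beta^2)\Delta g=(1+\beta^2)\big(2|\nabla u_a|^2+2\theta\,u_a\Delta u_a\big).$$
After division by $(1+\beta^2)\Psi$, Lemma \ref{lem_main} therefore reads
$$\partial_a\log\Psi\geq\frac{1+\theta}2|\nabla\log\Psi|^2-\frac n{2a}\big(1-\sqrt{1-\theta^2}\big).$$

Let $\gamma:[0,t]\to M$ run along a minimal geodesic from $y$ to $x$, with speed $(1+\theta)\,d(x,y)/(t+s)$. The total length is $d(x,y)$ by \eqref{integrals}. Completing the square,
$$\frac d{da}\log\Psi(a,\gamma(a))\geq-\frac{(1+\theta)\,d(x,y)^2}{2(t+s)^2}-\frac n{2a}\big(1-\sqrt{1-\theta^2}\big).$$
By \eqref{integrals}, the integral of the right-hand side over $[0,t]$ is $-\log K$. Since $\Psi(0,y)=(P_{t-s}\varphi(y))^2$ and $\Psi(t,x)=P_t(\varphi^2)(x)$, this is \eqref{harnack}.
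\end{proof}

\begin{prop}\label{prop_trace}
For $0<s<t$, the operator $P_{t-s}:L^2(\nu_t)\to L^2(\nu_s)$ satisfies
$$\|P_{t-s}\|_\HS^2\leq(1-s/t)^{-n}.$$
\end{prop}

\begin{proof}
Its kernel with respect to $\nu_t$ is $H_{t-s}(y,z)/H_t(o,z)$. By Proposition \ref{prop_harnack} and \eqref{moment},
\begin{align*}
\|P_{t-s}\|_\HS^2&=\iint\frac{H_{t-s}(y,z)^2}{H_t(o,z)}\,d\vol(z)\,d\nu_s(y)\\
&\leq\Big(\frac{t^2}{t^2-s^2}\Big)^{n/2}\Big(1-\frac{2s}{t+s}\Big)^{-n/2}=\Big(\frac t{t-s}\Big)^n.\qedhere
\end{align*}
\end{proof}

\subsection{Proof of Theorem \ref{thm_main}}

Applied to harmonic functions alone, Proposition \ref{prop_trace} would give the bound $(1-q)^{-n}$, which is too large by a factor $(1-q^2)^{-1}$. On $\R^n$ this factor reflects the fact that a harmonic polynomial of degree $d$ gives rise to caloric polynomials of degrees $d,d+2,d+4,\dots$. On manifolds, the structure of caloric functions of polynomial growth has been used to bound their number in terms of $h_d$ \cite{LZ,CM21}. We need the converse, and we get it by building such functions on large bounded domains only.

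We may assume that $M$ is noncompact, since otherwise all harmonic functions are constant. Fix $q\in(0,1)$ and a finite set of distinct pairs $(i_k,j_k)$, $1\leq k\leq N_0$, with $i_k\geq1$, $d_{i_k}<\infty$ and $j_k\geq0$. Order them so that $e_k:=d_{i_k}+2j_k$ is nondecreasing. We shall prove that
\begin{equation}\label{goal}
\sum_{k\leq N_0}q^{e_k}\leq(1-q)^{-n}.
\end{equation}
Taking the supremum over all such sets then gives $(1-q^2)^{-1}\sum_iq^{d_i}\leq(1-q)^{-n}$, which is the first inequality of the theorem. Inequality \eqref{series} follows from \eqref{euclid}, because
$$\sum_{d\geq0}h_d(M)q^d\leq\sum_i\ \sum_{d\in\mathbb N,\ d\geq d_i}q^d\leq\frac1{1-q}\sum_iq^{d_i}.$$

Fix $\eta\in(0,1)$, and let $I:=\max_ki_k$. By definition of the growth orders, we can pick successively linearly independent functions $u_i\in\mathcal H_{d_i+\eta}(M)$, $i\leq I$. They are linearly independent on some ball $B_0=B(o,r_0)$. So there are $\chi_i\in C_c^\infty(B_0)$ with $\int\chi_iu_{i'}\,d\vol=\delta_{ii'}$. The linear forms
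$$\ell_k(f):=\int f\,(-\Delta)^{j_k}\chi_{i_k}\,d\vol$$
are bounded on $L^2(\nu_1)$, since $H_1(o,\cdot)$ is bounded from below on $B_0$. Let $L$ be a large integer, and set
$$T:=q^{-L},\qquad R:=T^{(1+\eta)/2}.$$
The positive constants $c$, $C$ below do not depend on $L$.

\medskip\noindent\emph{Step 1: local caloric functions.}
Let $\Omega$ be a smooth domain with $B(o,R)\subset\Omega\subset B(o,2R)$, and let $z$ be a point at distance $3R$ from $o$. On $\Omega$, the function $\rho=d(z,\cdot)$ takes values in $[R,5R]$. By Laplacian comparison, $\Delta\rho^{-n}\geq2n\rho^{-n-2}$ there, in the weak sense. With $\rho^{-n}$ as a barrier, the maximum principle shows that a solution of $-\Delta v=f$ in $\Omega$ vanishing on $\partial\Omega$ satisfies $\sup|v|\leq CR^2\sup|f|$.

Define $v_{i,0}:=u_i$ and, for $j\geq1$, let $v_{i,j}$ solve $-\Delta v_{i,j}=v_{i,j-1}$ in $\Omega$ with zero boundary values. Then $|v_{i,j}|\leq CR^{d_i+\eta+2j}$ on $\Omega$. The functions
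$$w_k(y,s):=\sum_{l=0}^{j_k}\frac{(s-1)^l}{l!}\,v_{i_k,j_k-l}(y)$$
satisfy $(\partial_s+\Delta)w_k=0$ and $w_k(\cdot,1)=v_{i_k,j_k}$. As $T\leq R^2$, we also have $|w_k|\leq CR^{e_k+\eta}$ on $\overline\Omega\times[1,T]$.

\medskip\noindent\emph{Step 2: truncation.}
Let $\varphi_k$ be equal to $w_k(\cdot,T)$ on $\Omega$ and to zero elsewhere. Then
\begin{equation}\label{topnorm}
\|\varphi_k\|_{L^2(\nu_T)}\leq CR^{e_k+\eta}.
\end{equation}
Start the diffusion at $y\in B_0$, and stop it at the minimum $\tau$ of $T-1$ and its exit time from $\Omega$. By It\^o's formula, $w_k(y,1)=\mathbb E\,w_k(X_\tau,1+\tau)$, whereas $P_{T-1}\varphi_k(y)=\mathbb E\,\varphi_k(X_{T-1})$. The two random variables coincide unless the diffusion leaves $\Omega$ by time $T-1$. For $R\geq2r_0$, this requires a displacement of at least $R/2$. Hence \eqref{exit} gives
\begin{equation}\label{trunc}
\sup_{B_0}\big|P_{T-1}\varphi_k-v_{i_k,j_k}\big|\leq CR^{e_k+\eta}\exp(-T^\eta/32).
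\end{equation}

\medskip\noindent\emph{Step 3: determinants.}
Fix $N\leq N_0$. Integrating by parts,
$$\ell_k(v_{i_{k'},j_{k'}})=\int\chi_{i_k}\,(-\Delta)^{j_k}v_{i_{k'},j_{k'}}\,d\vol .$$
This vanishes if $j_k>j_{k'}$, and equals $\delta_{kk'}$ if $j_k=j_{k'}$. After the indices $k\leq N$ are rearranged according to $j_k$, the matrix of these numbers is triangular with ones on the diagonal. Its determinant is therefore $1$. Its entries are bounded by a power of $T$, while the error in \eqref{trunc} decays faster than any power of $T$. So for $L$ large,
$$\det\big(\ell_k(P_{T-1}\varphi_{k'})\big)_{k,k'\leq N}\geq\frac12.$$
By \eqref{det} and \eqref{topnorm}, the operator $P_{T-1}:L^2(\nu_T)\to L^2(\nu_1)$ satisfies
$$\prod_{k\leq N}\sigma_k(P_{T-1})^2\geq c\,R^{-2\sum_{k\leq N}(e_k+\eta)}=c\,q^{L\sum_{k\leq N}(1+\eta)(e_k+\eta)}.$$
Now $P_{T-1}=A_1\cdots A_L$, where $A_l$ is the heat operator from $L^2(\nu_{q^{-l}})$ to $L^2(\nu_{q^{1-l}})$. Proposition \ref{prop_trace} gives $\|A_l\|_\HS^2\leq(1-q)^{-n}$, and Lemma \ref{lem_count} yields
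$$\sum_{k\leq N_0}q^{(1+\eta)(e_k+\eta)}\leq(1-q)^{-n}.$$
Letting $\eta\to0$ proves \eqref{goal}. \qed

\subsection{Proof of Corollary \ref{cor_main}}

If $h_d(M)\geq h_d(\R^n)+1$ for all large integers $d$, then $\sum_d(h_d(M)-h_d(\R^n))q^d$ tends to $+\infty$ as $q\to1$. This contradicts \eqref{series}, and proves the first statement.

For the second, we use the following form of Stirling's formula, valid for positive integers $d$ and $m$ \cite[Chapter 10, Lemma 7]{MS}:
\begin{equation}\label{stirling}
\frac{(d+m)^{d+m}}{d^dm^m}\leq\sqrt{\frac{8dm}{d+m}}\binom{d+m}{m}.
\end{equation}
Take $m=n-1$ and $q=d/(d+m)$. Theorem \ref{thm_main} gives
$$h_d(M)\leq q^{-d}\sum_iq^{d_i}\leq(1+q)\frac{(d+m)^{d+m}}{d^dm^m},$$
while \eqref{euclid} can be written as $h_d(\R^n)=(1+q)\binom{d+m}m$. We conclude with \eqref{stirling}. \qed

\subsection{Proof of Theorem \ref{thm_kahler}}

Let $f\not\equiv0$ be holomorphic of polynomial growth, and set $g:=|f|^2$. The real and imaginary parts of $f$ are harmonic, and their gradients are orthogonal and of equal length. Hence $|\nabla g|^2=g\Delta g$, and $g$, $\Delta g$ have polynomial growth. By \eqref{local} and the Cauchy--Schwarz inequality,
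$$|\nabla P_ag|^2\leq P_ag\cdot P_a\Delta g,\qquad\text{that is}\qquad\partial_a\log P_ag\geq|\nabla\log P_ag|^2 .$$
Integrating along a minimal geodesic from $y$ to $o$, run at constant speed over $[0,t]$, we obtain
\begin{equation}\label{fock}
|f(y)|^2\leq e^{d(o,y)^2/(4t)}\int|f|^2d\nu_t .
\end{equation}

Fix $\eta>0$ and $N_0$ with $d^\C_{N_0}<\infty$. Choose linearly independent functions $f_k\in\mathcal O_{d_k^\C+\eta}(M)$, $k\leq N_0$, and let $E_l$ be their span, equipped with the norm of $L^2(\nu_{q^{-l}})$. Let $A_l:E_l\to E_{l-1}$ be the identity map, and set $t=q^{-l}$.

For an orthonormal basis $(\psi_k)$ of $E_l$, the sum $\sum_k|\psi_k(y)|^2$ is the supremum of $|f(y)|^2$ over unit vectors $f\in E_l$. So \eqref{fock} and \eqref{moment}, with $n=2m$, give
$$\|A_l\|_\HS^2=\int\sum_k|\psi_k|^2d\nu_{qt}\leq\int e^{d(o,\cdot)^2/(4t)}d\nu_{qt}\leq(1-q)^{-m}.$$
Also by \eqref{moment}, $\|f_k\|_{E_L}^2\leq Cq^{-L(d_k^\C+\eta)}$. We apply \eqref{det} to $A_1\cdots A_L$, with $\varphi_k=f_k$ and with $(\ell_k)$ the dual basis. The determinant equals $1$, so the assumption of Lemma \ref{lem_count} holds with $e_k=d_k^\C+\eta$. Letting $\eta\to0$ and taking the supremum over $N_0$ gives the main inequality.

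The two consequences follow as in the proof of Corollary \ref{cor_main}, since $\dim\mathcal O_d(\C^m)=\binom{d+m}m$ has generating function $(1-q)^{-m-1}$. \qed

\section{Harmonic functions of almost linear growth}

In this section, the Hessian term is used in the same direction as in \cite{BF}. When it is small, gradients are almost constant, and a tangent space has no room for many more than $n$ almost constant orthonormal gradients.

\subsection{Oscillation of the Gram matrix}

Let $u_1,\dots,u_N$ be harmonic functions of polynomial growth. Consider the $N\times N$ matrices
$$G:=\big(\langle\nabla u_i,\nabla u_j\rangle\big)_{i,j},\qquad S:=G^{1/2},\qquad\Gamma(t):=\int G\,d\nu_t .$$
The following is a matrix version of the key lemma of \cite{BF}. Working with $S$ rather than $G$ avoids any loss depending on $N$.

\begin{lem}\label{lem_gram}
For $t>0$, let $\overline S:=\int S\,d\nu_t$. Then
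$$\int\|S-\overline S\|_\HS^2\,d\nu_t\leq2t\,\tr\Gamma'(t).$$
\end{lem}

\begin{proof}
Bochner's formula gives $\Delta\tr G\geq2\sum_i|\Hess u_i|^2$. By \eqref{maxp}, for $t'>t$,
$$\tr\Gamma(t')-\tr\Gamma(t)\geq2\int_t^{t'}\!\!\int\sum_i|\Hess u_i|^2d\nu_s\,ds .$$
We divide by $t'-t$ and let $t'\to t$. Fatou's lemma gives
$$\tr\Gamma'(t)\geq2\int\sum_i|\Hess u_i|^2d\nu_t.$$

In a local orthonormal frame, $S=(A^{\mathsf T}A)^{1/2}$, where $A$ is the $n\times N$ matrix with columns $\nabla u_i$. The map $A\mapsto(A^{\mathsf T}A)^{1/2}$ is $\sqrt2$-Lipschitz for the Hilbert--Schmidt norm, by the inequality of Araki and Yamagami \cite{AY}. So $S$ is locally Lipschitz. Using a frame whose covariant derivative vanishes at the point under consideration, we get
$$\sum_{i,j}|\nabla S_{ij}|^2\leq2\sum_i|\Hess u_i|^2$$
almost everywhere. It remains to apply the Poincar\'e inequality \eqref{local} to each entry of $S$.
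\end{proof}

\subsection{Proof of Theorem \ref{thm_linear}}

Let $u_1,\dots,u_N\in\mathcal H_{1+\epsilon}(M)$ be linearly independent and vanish at $o$. We have to show that $N\leq n/(1-2\epsilon)^2$.

The matrix $\Gamma(t)$ is positive definite. By the Cheng--Yau estimate and \eqref{moment}, its entries are $O(t^\epsilon)$ as $t\to\infty$. Thus $\log\det\Gamma(t)\leq N\epsilon\log t+C$ for $t\geq1$. Given $\epsilon'\in(\epsilon,1/2)$, there is therefore a time $t$ such that
$$t\,\tr\big(\Gamma(t)^{-1}\Gamma'(t)\big)\leq N\epsilon'.$$
The left-hand side is invariant under linear changes of the basis $(u_i)$, so we may assume that $\Gamma(t)$ is the identity. Lemma \ref{lem_gram} then gives
$$\tr(\overline S^2)=N-\int\|S-\overline S\|_\HS^2\,d\nu_t\geq(1-2\epsilon')N.$$
On the other hand, $\overline S^2\leq\int S^2d\nu_t=\mathrm{Id}$, so that $0\leq\overline S\leq\mathrm{Id}$. At every point $S$ has rank at most $n$, and hence $\tr S\leq\sqrt n\,\|S\|_\HS$. Therefore
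$$\tr(\overline S^2)\leq\tr\overline S\leq\sqrt n\int\|S\|_\HS\,d\nu_t\leq\sqrt{nN}.$$
Combining the two bounds gives $N\leq n/(1-2\epsilon')^2$, and we let $\epsilon'\to\epsilon$.

Finally, if $\epsilon<1/(4n+4)$ then $(1-2\epsilon)^2>n/(n+1)$, so $N<n+1$. This proves the last statement. \qed

\begin{rmq}
The order $1/n$ of the gap is the one suggested by cones. Let $n=2p+1$ with $p\geq2$, and consider the singular Ricci-flat cone over $\mathbb S^p\times\mathbb S^p$. The first eigenvalue of its cross-section is $p(n-2)/(p-1)$, with multiplicity $n+1$. The cone thus carries $n+1$ independent homogeneous harmonic functions of degree $1+\epsilon$, where $\epsilon(\epsilon+n)=p/(p-1)$, so that $\epsilon\leq2/n$.
\end{rmq}

\end{document}
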